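# The super tree property and the P-ideal dichotomy are weaker than a Woodin limit of Woodin cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** The super tree property ITP characterizes supercompactness among inaccessible cardinals, and ITP(ω₂) has been expected to be equiconsistent with a supercompact cardinal. We show that it is much weaker. ITP(ω₂) and the full P-ideal dichotomy hold together in the Blue–Larson–Sargsyan extension of a minimal Nairian model. Their conjunction is therefore strictly weaker in consistency strength than a Woodin limit of Woodin cardinals.

## 1. Introduction

### The problem and previous results

An inaccessible cardinal is supercompact if and only if it has the super tree property ITP (Magidor [11]). Weiß [18] formulated ITP for small cardinals and forced ITP(ω₂) from a supercompact cardinal, a hypothesis he described as "supposedly optimal". PFA implies ITP(ω₂) [17], and deriving ITP(ω₂) from a principle has been taken as evidence that the principle has supercompact strength [13].

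Todorcevic's P-ideal dichotomy PID is another global consequence of PFA. It too was shown consistent from a supercompact cardinal [15]. To my knowledge, supercompactness has remained the best upper bound for each principle. The known lower bounds come from failures of square.

Forcing over determinacy models has lowered the upper bounds for other consequences of forcing axioms.

- Woodin [19] obtained $\mathsf{MM}^{++}(\mathfrak c)$.
- Caicedo, Larson, Sargsyan, Schindler, Steel and Zeman [5] added $\neg\square(\omega_3,\omega)$.
- After [10] and [2], Blue, Larson and Sargsyan [3] obtained $\neg\square(\lambda,\omega)$ for all regular $\lambda\ge\omega_2$, from less than a Woodin limit of Woodin cardinals. They ask which natural combinatorial principles do have the strength of a superstrong cardinal.
- Mohammadpour and Sargsyan [12] obtained dense ideals over the same ground models. They also report that Blue, Sargsyan and Trang have forced the Strong Reflection Principle at $\omega_3$.

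### What is new

**Main Theorem.** *The ZFC extension of a minimal Nairian model constructed in [3] satisfies* ITP(ω₂) *and* PID.

**Corollary.** *The theory* ZFC + ITP(ω₂) + PID *is consistent relative to, and strictly weaker in consistency strength than,* ZFC + *"there is a Woodin limit of Woodin cardinals".*

Thus none of ITP(ω₂), the strong tree property at ω₂, and PID has the strength of a supercompact cardinal, or even of a superstrong cardinal. Since ITP(ω₂) refutes $\square(\lambda,\omega_1)$ for all regular $\lambda\ge\omega_2$ [18], the theorem also strengthens the failures of square obtained in [3].

### The method

The starting point is the argument in the last section of [5]. One forces simultaneously over a determinacy model $V$ and over an inner model $N$ closed under ordinal definability. A large cardinal of $N$ has size $\omega_2$ in the extension of $V$, so $\mathsf{MM}^{++}(\mathfrak c)$ threads every coherent sequence on it. The thread is essentially unique, hence definable, hence in the extension of $N$.

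There are two obstacles to using this for ITP or PID. First, the witnesses are far from unique. Second, the usual posets producing them can have size $2^{\mathfrak c}$, while the larger model is only known to satisfy a forcing axiom for posets of size $\mathfrak c$.

Theorem 4.2 removes both obstacles by replacing uniqueness with a Baire category argument. It shows that *every* branch of a thin list belongs to the smaller extension. It also shows that *every* set orthogonal to a P-ideal is covered by an orthogonal set from the smaller extension. This cuts the posets down to size $\mathfrak c$, and then pulls the witnesses back.

## 2. Definitions and cited results

A *list* on $\lambda$ is a sequence $\langle d_c:c\in P_{\omega_2}(\lambda)\rangle$ with $d_c\subseteq c$. Its levels are the sets
$$L_c=\{d_e\cap c: c\subseteq e\in P_{\omega_2}(\lambda)\}.$$
The list is *thin* if $|L_c|\le\omega_1$ for a club of $c$. A set $Y\subseteq\lambda$ is a *cofinal branch* if $Y\cap c\in L_c$ for all $c$. It is an *ineffable branch* if $\{c:d_c=Y\cap c\}$ is stationary. Ineffable branches are cofinal.

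**ITP(ω₂)** says that for every $\lambda\ge\omega_2$, every thin list on $\lambda$ has an ineffable branch. The *strong tree property* asks only for a cofinal branch.

A *P-ideal* on $X$ is an ideal $\mathcal I\subseteq[X]^{\le\omega}$ containing the finite sets, such that any countably many members of $\mathcal I$ are almost contained in a single member. A set $Y\subseteq X$ is *orthogonal* to $\mathcal I$, written $Y\perp\mathcal I$, if it includes no infinite member of $\mathcal I$. Equivalently, $Y$ meets each member of $\mathcal I$ in a finite set.

**PID** says that for every P-ideal $\mathcal I$ on any set $X$, either some uncountable $A\subseteq X$ has $[A]^{\omega}\subseteq\mathcal I$, or $X$ is a countable union of sets orthogonal to $\mathcal I$.

$\mathsf{PFA}(\mathfrak c)$ is PFA for posets of size at most $\mathfrak c$. We write $\mathrm{OD}(z)$ for "ordinal definable from $z$". Let $\mathsf T_0$ be the theory
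$$\mathsf{ZF}+\mathsf{AD}_{\mathbb R}+\text{“}\Theta\text{ is regular”}+V=L(P(\mathbb R)).$$
It implies DC (Solovay [14]) and $\mathsf{AD}^+$ (Woodin; see [5, §1]). We use the following standard consequences of determinacy:

- every set of reals has the Baire property and the perfect set property;
- wellordered unions of meager sets are meager;
- there is no $\omega_1$-sequence of distinct reals;
- the cone filter on the Turing degrees is a countably complete ultrafilter.

**Fact 2.1** (Solovay [14]). *Under $\mathsf T_0$ there is a definable normal, fine, countably complete ultrafilter on $P_{\omega_1}(\mathbb R)$.*

**Fact 2.2** (Woodin; see [4, Theorem 3.4] or [6, §2]). *Assume $\mathsf T_0$. Let $S$ be a set of ordinals and let $B\subseteq2^\omega$ be $\mathrm{OD}(S)$. There are an $\mathrm{OD}(S)$ set of ordinals $T$ and a formula $\varphi$ such that $y\in B$ if and only if $L[T,y]\models\varphi(T,y)$.*

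**Fact 2.3** (Woodin [19], especially Theorems 9.36 and 9.39). *Assume $\mathsf T_0$. The poset $\mathbb P_{\max}$ is σ-closed. If $G\subseteq\mathbb P_{\max}$ is $V$-generic, then $|\mathbb R|=\omega_2$ in $V[G]$. If $G'\subseteq\mathrm{Add}(\omega_3,1)$ is $V[G]$-generic, then $G'$ adds no subsets of $\omega_2$, and*
$$V[G][G']\models\mathsf{ZFC}+\mathfrak c=\omega_2+\mathsf{PFA}(\mathfrak c).$$

For $\xi<\Theta$, put
$$Z=\bigcup_{\beta<\xi}\beta^\omega,\qquad N=\mathrm{HOD}_Z\cap V_\xi .$$
Here $\mathrm{HOD}_Z$ is the class of sets hereditarily ordinal definable from members of $Z$. If $N\models\mathsf{ZF}$, then $N$ is a *Nairian model*. This is the presentation of the models of [2, 3] used in [7, 12].

Let $\mathsf T_1$ be $\mathsf T_0$ together with Steel's Hod Pair Capturing and the existence of a *minimal* Nairian model [3, Definition 1.1]. These additional hypotheses enter only through the next result.

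**Fact 2.4** (Blue–Larson–Sargsyan). *$\mathsf T_1$ is consistent relative to a Woodin limit of Woodin cardinals. Assume $\mathsf T_1$. Let $N$ be a minimal Nairian model of height $\xi$, and let $G\subseteq\mathbb P_{\max}$ be $V$-generic.*

1. *If $X\in N[G]$, then every function $\omega_1\to X$ in $V[G]$ belongs to $N[G]$.*
2. *There is a definable class iteration $\mathbb Q$ of $N[G]$ whose initial segments $\mathbb Q_\alpha\in N[G]$, for $\alpha<\xi$, are ${<}\omega_2$-directed closed in $N[G]$. For generic $H\subseteq\mathbb Q$, the model $N[G][H]=\bigcup_{\alpha<\xi}N[G][H_\alpha]$ satisfies* ZFC.

Item 1 is [3, Theorem 1.3(11)]. For item 2, see [3, Theorem 1.2, §2 and Part 1]; the iteration is also described in [12, §2.4]. For the consistency statement, see [3, §1] and [12, §1].

## 3. A Baire category lemma

Assume $\mathsf T_0$. The following proof uses Vopěnka forcing in the manner of the dichotomy theorems of Hjorth [8] and Woodin (see [6]).

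**Lemma 3.1.** *Let $S$ be a set of ordinals and let $B\subseteq2^\omega$ be nonempty and $\mathrm{OD}(S)$. Suppose $B\subseteq\bigcup_{n<\omega}F_n$, where the $F_n$ are arbitrary closed sets. Then there is a closed $\mathrm{OD}(S)$ set $K$ that meets $B$ and is contained in some $F_n$.*

*Proof.* Take $T$ and $\varphi$ from Fact 2.2. For a real $x$, let $\mathcal H_x$ be the class of sets hereditarily ordinal definable from the parameter $T$ in $L[T,x]$. This model and its canonical wellorder depend only on the Turing degree of $x$.

We first show that, on a cone of $x$, every real of $\mathcal H_x$ is $\mathrm{OD}(T)$ in $V$. Fix $\nu<\omega_1$. Either $\mathcal H_x$ has no $\nu$-th real on a cone, or a single real $r_\nu$ is its $\nu$-th real on a cone. The reals $r_\nu$ are distinct and $\mathrm{OD}(T)$. So the first alternative holds for some least $\nu_0<\omega_1$. Intersecting the cones for $\nu\le\nu_0$ gives the assertion.

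Fix $x$ in this cone with $b_0=B\cap L[T,x]\ne\emptyset$. Let $\mathbb V$ be the Vopěnka poset of $L[T,x]$. Its conditions are the nonempty subsets of $2^\omega\cap L[T,x]$ that are $\mathrm{OD}(T)$ in $L[T,x]$, ordered by inclusion. We identify it with its copy in $\mathcal H_x$, and write $\dot y$ for the canonical name of the generic real.

By Vopěnka's theorem, each $y\in2^\omega\cap L[T,x]$ determines an $\mathcal H_x$-generic filter $\{b:y\in b\}$, which interprets $\dot y$ as $y$. Hence $b_0$ forces $L[T,\dot y]\models\varphi(T,\dot y)$: a member of a stronger condition forcing the negation would give a contradiction. Since $\omega_1^V$ is inaccessible in $L[T,x]$, the model $\mathcal H_x$ contains only countably many subsets of $\mathbb V$.

Suppose no $b\le b_0$ is contained in any $F_n$. Given $b\le b_0$ and $n$, we can then intersect $b$ with a basic open set disjoint from $F_n$ and obtain a condition. Build in $V$ an $\mathcal H_x$-generic filter containing $b_0$ and, for every $n$, a condition of this kind. Its generic real lies in $B\setminus\bigcup_nF_n$, a contradiction.

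So some $b\le b_0$ is contained in some $F_n$. Let $K$ be the closure of $b$. It is coded by the tree $\{y{\restriction}m:y\in b,\ m<\omega\}$. This tree belongs to $\mathcal H_x$, and is therefore $\mathrm{OD}(S)$. ∎

We recover a known fact: *every member of a countable $\mathrm{OD}(S)$ set $B\subseteq2^\omega$ is $\mathrm{OD}(S)$.* Otherwise, apply the lemma to the set of members of $B$ that are not $\mathrm{OD}(S)$, covered by singletons.

## 4. The transfer theorem

Assume $\mathsf T_0$, and let $N=\mathrm{HOD}_Z\cap V_\xi$ be any Nairian model with $\xi<\Theta$. Finite sequences from $Z$ are coded by single members of $Z$. So if $A\subseteq X\in N$ and $A$ is ordinal definable from finitely many members of $Z$, then $A\in N$.

**Lemma 4.1.**

1. *For each nonempty $X\in N$ there are $z\in Z$ and an $\mathrm{OD}(z)$ surjection $Z\to X$.*
2. *There is an ordinal definable normal, fine, countably complete ultrafilter $\mu$ on $P_{\omega_1}(Z)$.*

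*Proof.* (1) Choose $z$ so that $X$ and some $x_0\in X$ are $\mathrm{OD}(z)$. For $w\in Z$, the canonical wellorder of $X\cap\mathrm{OD}(w)$ belongs to $N$, so it has length less than $\xi$. Send $\langle\beta\rangle^\frown w$ to the $\beta$-th element of this wellorder, or to $x_0$ if there is none.

(2) Since $\xi<\Theta$, there is a surjection $\pi:\mathbb R\to Z$. Push Solovay's measure forward along $\tau\mapsto\pi[\tau]$. If $\pi'$ is another surjection, fineness and normality give $\pi[\tau]=\pi'[\tau]$ for almost all $\tau$. So the resulting measure does not depend on $\pi$. ∎

From now on, "almost every $\sigma$" refers to $\mu$. By induction on length, normality extends to finite sequences in two equivalent forms.

- If for each $t\in Z^{<\omega}$ a statement $\psi(t,\sigma)$ holds for almost every $\sigma$, then almost every $\sigma$ satisfies $\psi(t,\sigma)$ for all $t\in\sigma^{<\omega}$.
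- If almost every $\sigma$ satisfies $\psi(t,\sigma)$ for some $t\in\sigma^{<\omega}$, then a single $t$ works for almost every $\sigma$.

**Theorem 4.2.** *Let $\mathbb P\in N$ be σ-closed in $V$, and let $g\subseteq\mathbb P$ be $V$-generic. Let $\omega\le\lambda<\xi$, and let $Y\in V[g]$ be a subset of $\lambda$.*

**(a)** *Let $B\in N[g]$ be a function on $[\lambda]^{\le\omega}$. Suppose that in $V[g]$, for every $a$, we have $Y\cap a\in B(a)$ and $\mathbb R$ does not inject into $B(a)$. Then $Y\in N[g]$.*

**(b)** *Suppose that $\mathcal I\in N[g]$ is a P-ideal on $\lambda$ in $V[g]$, and $Y\perp\mathcal I$. Then there is $C\in N[g]$ with $Y\subseteq C\subseteq\lambda$ and $C\perp\mathcal I$.*

The proof finds definable approximations to $Y$ on countable sets and glues them using $\mu$ and Baire category. Combining these two notions of largeness is an idea of Woodin; compare weak comeagerness in [12].

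*Proof.* By DC, $\mathbb P$ adds no countable sequences of ordinals. In case (a), let $\mathcal A=\{\{\alpha\}:\alpha\in\lambda\setminus Y\}$. In case (b), let $\mathcal A$ be the set of infinite members of $\mathcal I$. In either case it suffices to find $C\in N[g]$ such that
$$Y\subseteq C\subseteq\lambda\quad\text{and no member of }\mathcal A\text{ is a subset of }C.\tag{$*$}$$

Fix a name $\dot Y\in V$, a name $\dot B$ or $\dot{\mathcal I}$ in $N$, and the corresponding name $\dot{\mathcal A}$. Forcing is always over $V$. Let $p_*$ be any condition forcing the hypotheses. By density, it is enough to find a name $\dot C\in N$ and an extension of $p_*$ forcing $(*)$.

**Step 1: coding.** Choose $z\in Z$ so that $\mathbb P$, $p_*$, the name $\dot B$ or $\dot{\mathcal I}$, and some surjection
$$Z\to\mathbb P\times\lambda\times[\lambda]^{\le\omega},\qquad x\mapsto(p_x,\alpha_x,a_x)$$
are all $\mathrm{OD}(z)$. We make no such assumption about $\dot Y$.

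For $t\in Z^{<\omega}$, define a condition $p(t)$ recursively. Put $p(\emptyset)=p_*$. Put $p(t^\frown x)=p_x$ if $p_x\le p(t)$, and $p(t^\frown x)=p(t)$ otherwise.

For $s\in Z^\omega$, the conditions $p(s{\restriction}m)$ decrease. Call any common lower bound of them a *bound for $s$*. Bounds exist by σ-closure. Put
$$\begin{aligned}
\lambda_s&=\{\alpha_{s(n)}:n<\omega\},\\
Y_s&=\{\alpha\in\lambda_s:\exists m\ \ p(s{\restriction}m)\Vdash\alpha\in\dot Y\},\\
\mathcal A_s&=\{a_{s(n)}:n<\omega\text{ and }\exists m\ \ p(s{\restriction}m)\Vdash a_{s(n)}\in\dot{\mathcal A}\}.
\end{aligned}$$
Call $s$ *decisive* if for each $\alpha\in\lambda_s$, some $p(s{\restriction}m)$ decides "$\alpha\in\dot Y$". A *cover for $s$* is a subset of $\lambda$ that includes $Y_s$ and includes no member of $\mathcal A_s$.

**Step 2: every decisive $s$ has an $\mathrm{OD}(z,s)$ cover.** The pair $(z,s)$ is coded by a set of ordinals. The map $y\mapsto\{n:\alpha_{s(n)}\in y\}$ is an $\mathrm{OD}(z,s)$ homeomorphism of $P(\lambda_s)$ onto a closed subset of Cantor space. So Section 3 applies to $\mathrm{OD}(z,s)$ subsets of $P(\lambda_s)$. Note also that every bound for $s$ forces $\dot Y\cap\lambda_s=Y_s$.

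*Case (a).* Let
$$B_s=\{y\subseteq\lambda_s:\text{every bound for }s\text{ forces }y\in\dot B(\lambda_s)\}.$$
This set is $\mathrm{OD}(z,s)$, and $Y_s\in B_s$. Any bound for $s$ forces $B_s\subseteq\dot B(\lambda_s)$, so $\mathbb R$ does not inject into $B_s$. By the perfect set property, $B_s$ is countable. Hence $Y_s$ is $\mathrm{OD}(z,s)$. It is a cover, because each member of $\mathcal A_s$ is the singleton of an ordinal forced out of $\dot Y$.

*Case (b).* Here $\mathcal A_s$ is $\mathrm{OD}(z,s)$. So is
$$B_s=\{y\subseteq\lambda_s:\text{every bound for }s\text{ forces }y\perp\dot{\mathcal I}\},$$
and again $Y_s\in B_s$. Since $\mathcal A_s$ is countable, there are a bound $q$ for $s$ and a countable set $a^*\in V$ such that $q\Vdash a^*\in\dot{\mathcal I}$ and $a^*$ almost contains each member of $\mathcal A_s$. Every $y\in B_s$ has finite intersection with $a^*$. Therefore $B_s$ is covered by the countably many closed sets
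$$F_u=\{y\subseteq\lambda_s:y\cap a^*\subseteq u\},\qquad u\in[a^*]^{<\omega}.$$

Call a subset of $\lambda_s$ *safe* if it is $\mathrm{OD}(z,s)$ and includes no member of $\mathcal A_s$. Let $B'$ be the set of $y\in B_s$ with no safe superset. Then $B'$ is $\mathrm{OD}(z,s)$.

Suppose $B'\ne\emptyset$. Lemma 3.1 gives an $\mathrm{OD}(z,s)$ set $K$ that meets $B'$ and is contained in some $F_u$. The set $\bigcup K$ has finite intersection with $a^*$, whereas each member of $\mathcal A_s$ has infinite intersection with $a^*$. So $\bigcup K$ is safe. It includes a member of $B'$, a contradiction. Hence $Y_s$ has a safe superset, and this is the required cover.

**Step 3: gluing.** For countably infinite $\sigma\subseteq Z$, regard $\sigma^\omega$ as a copy of Baire space, with basic open sets $[t]_\sigma$ for $t\in\sigma^{<\omega}$.

By fineness and normality, almost every $\sigma$ has the following property. For all $t\in\sigma^{<\omega}$ and $x\in\sigma$, there is $x'\in\sigma$ such that $p(t^\frown x')$ decides "$\alpha_x\in\dot Y$". For such $\sigma$, comeager many $s\in\sigma^\omega$ are decisive and have range $\sigma$.

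Let $O(s,\zeta)$ be the $\zeta$-th subset of $\lambda$ in the canonical wellorder of $\mathrm{OD}(z,s)$, or $\emptyset$ if there is none. By Step 2, for almost every $\sigma$ the sets
$$\{s\in\sigma^\omega:O(s,\zeta)\text{ is a cover for }s\},\qquad\zeta\in\mathrm{Ord},$$
have comeager union. Wellordered unions of meager sets are meager. So one of these sets is nonmeager, and hence comeager in some $[t]_\sigma$.

By normality, a single sequence $t_0$ serves for almost every $\sigma$. Let $\zeta(\sigma)$ be the least corresponding ordinal, or $0$ if there is none. Then for almost every $\sigma$:
$$O(s,\zeta(\sigma))\text{ is a cover for }s,\text{ for comeager many }s\in[t_0]_\sigma.\tag{1}$$

For $\alpha<\lambda$, put
$$E_{\sigma,\alpha}=\{s\in\sigma^\omega:\alpha\in O(s,\zeta(\sigma))\}.$$
Let $R(t,\alpha)$ say that $E_{\sigma,\alpha}$ is comeager in $[t]_\sigma$ for almost every $\sigma$. Define
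$$\dot C=\{(\check\alpha,q):q\le p(t_0),\text{ and }R(t,\alpha)\text{ for all }t\supseteq t_0\text{ with }p(t)\le q\}.$$

The relation $R$ depends on the function $\sigma\mapsto\zeta(\sigma)$ only through its class modulo $\mu$. Fix an ordinal $\gamma$ bounding this function. By DC, the ultrapower of $\gamma$ by $\mu$ is wellordered, so the class is definable from $\mu$, $\gamma$ and its rank. Hence $\dot C$ is $\mathrm{OD}(z,t_0)$, and **$\dot C\in N$**.

**Step 4: $p(t_0)\Vdash\dot Y\subseteq\dot C$.** Suppose $q\le p(t_0)$ forces $\alpha\in\dot Y$, and let $t\supseteq t_0$ satisfy $p(t)\le q$. Almost every $\sigma$ contains the entries of $t$ and some $x$ with $\alpha_x=\alpha$. For such $\sigma$, every $s\in[t]_\sigma$ with range $\sigma$ has $\alpha\in Y_s$. By (1), $R(t,\alpha)$ holds. Hence $(\check\alpha,q)\in\dot C$.

**Step 5: $p(t_0)$ forces that $\dot C$ includes no member of $\dot{\mathcal A}$.** Otherwise there are $q\le p(t_0)$ and a countable set $a\in V$ such that $q$ forces $a\in\dot{\mathcal A}$ and $a\subseteq\dot C$. Choose $x$ with $p_x=q$ and $a_x=a$, and put $t_1=t_0{}^\frown x$. Then $a\in\mathcal A_s$ for every $s\supseteq t_1$.

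Let $\alpha\in a$ and $t\supseteq t_1$. Since $p(t)\Vdash\alpha\in\dot C$, some $r\le p(t)$ extends a condition $q'$ with $(\check\alpha,q')\in\dot C$. Extend $t$ to $t'$ with $p(t')=r$. Then $R(t',\alpha)$ holds. So $E_{\sigma,\alpha}$ is nonmeager in $[t]_\sigma$ for almost every $\sigma$.

By normality and countable completeness, we may fix $\sigma$ satisfying (1) and containing the entries of $t_1$, such that $E_{\sigma,\alpha}$ is nonmeager in $[t]_\sigma$ for all $\alpha\in a$ and all $t\in\sigma^{<\omega}$ extending $t_1$. By the Baire property, $E_{\sigma,\alpha}$ is comeager in $[t_1]_\sigma$ for each $\alpha\in a$.

Since $a$ is countable, comeager many $s\in[t_1]_\sigma$ satisfy $a\subseteq O(s,\zeta(\sigma))$. These $s$ also satisfy $a\in\mathcal A_s$, contradicting (1). ∎

## 5. Two consequences of PFA(𝔠)

In this section, assume $\mathsf{ZFC}+\mathfrak c=\omega_2+\mathsf{PFA}(\mathfrak c)$. We adapt the usual PFA arguments so that they use only posets of size $\omega_2$.

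### Thin lists

The next argument follows Baumgartner [1] and Viale–Weiß [17].

**Proposition 5.1.** *Let $|\lambda|=\omega_2$. A thin list on $\lambda$ with at most $\omega_2$ cofinal branches has an ineffable branch.*

*Proof.* In a club witnessing thinness, choose a continuous increasing sequence $\langle c_\gamma:\gamma<\omega_2\rangle$ with union $\lambda$. Let $T$ be the tree with levels $T_\gamma=\{\gamma\}\times L_{c_\gamma}$, ordered by restriction. Its levels have size at most $\omega_1$, and nodes at limit levels are determined by their predecessors. The set $\mathcal B$ of its cofinal branches corresponds to the set of cofinal branches of the list.

Put $t_\gamma=(\gamma,d_{c_\gamma})$. It suffices to find $b\in\mathcal B$ such that $\{\gamma:t_\gamma\in b\}$ is stationary. Suppose instead that each $b\in\mathcal B$ has a club $E_b\subseteq\omega_2$ with $t_\gamma\notin b$ for all $\gamma\in E_b$.

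Force with $\mathrm{Col}(\omega_1,\omega_2)$. Since $\mathfrak c>\omega_1$, Silver's branch lemma shows that this σ-closed forcing adds no cofinal branch to $T$. In the extension, fix an increasing sequence $\langle\gamma_i:i<\omega_1\rangle$ cofinal in the height of $T$, and put $T^*=\bigcup_iT_{\gamma_i}$.

Enumerate $\mathcal B$ without repetitions in type at most $\omega_1$. For each $b$, choose $m(b)\in b\cap T^*$ lying on no earlier branch. The *tails* $\{t\in b\cap T^*:t\ge m(b)\}$ are pairwise disjoint. If $t$ lies in the tail of $b$, put $\ell(t)=b$ and $r(t)=m(b)$. If $t\in T^*$ lies in no tail, put $\ell(t)=\emptyset$ and $r(t)=t$.

The range of $r$ meets each tail in one point. It therefore has no uncountable chain, since such a chain would eventually lie in a tail. Force with the usual ccc poset of finite specializing functions to add $f:\operatorname{ran}(r)\to\omega$ that is injective on chains. Put $h=f\circ r$. For $t,u\in T^*$,
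$$t<u\text{ and }h(t)=h(u)\quad\Longrightarrow\quad\ell(t)=\ell(u)\in\mathcal B\text{ and }t,u\in\ell(t).\tag{2}$$
Indeed, $r(t)$ and $r(u)$ both lie below or at $u$, so they are comparable, and hence equal. Thus $r(u)\le t<u$, which puts $t$ and $u$ in the same tail.

The two-step iteration is proper and has a dense subset of size $\omega_2$. In the ground model, fix surjections $e_\gamma:\omega_1\to T_\gamma$. For $i,j,\nu<\omega_1$, consider the dense set of conditions that:

- decide $\gamma_i$, $\gamma_j$, $h(e_{\gamma_i}(\nu))$ and $\ell(e_{\gamma_i}(\nu))$; and
- if the last value is a branch $b$, decide some $\gamma_{j'}$ so that $E_b\cap[\gamma_j,\gamma_{j'})\ne\emptyset$.

Apply $\mathsf{PFA}(\mathfrak c)$ to these sets. We obtain, in the ground model, an increasing sequence $\langle\gamma_i:i<\omega_1\rangle$ and functions $h,\ell$ on $\bigcup_iT_{\gamma_i}$ satisfying (2). Moreover, $\delta=\sup_i\gamma_i<\omega_2$ belongs to $E_b$ for every branch $b$ in the range of $\ell$.

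The function $h$ is constant on uncountably many predecessors of $t_\delta$. By (2), they all lie on a single branch $b\in\operatorname{ran}(\ell)$. Their levels are cofinal in $\delta$, so $t_\delta\in b$. This contradicts $\delta\in E_b$. ∎

### P-ideals

Let $\mathcal I$ be a P-ideal on $X$ and let $k\ge1$. Let $\mathcal I_k$ consist of the countable sets $b\subseteq X^k$ such that each coordinate projection is finite-to-one on $b$ and maps $b$ onto a member of $\mathcal I$.

Then $\mathcal I_k$ is a P-ideal. To see this, let $b_n\in\mathcal I_k$ for $n<\omega$. Take $a\in\mathcal I$ almost containing all their projections, and write $a$ as an increasing union of finite sets $u_n$. The set $\bigcup_n\big(b_n\cap(a\setminus u_n)^k\big)$ belongs to $\mathcal I_k$ and almost contains each $b_n$.

**Proposition 5.2.** *Let $\mathcal I$ be a P-ideal on a set $X$ of size at most $\omega_2$. Suppose that for each $k$, the family of sets orthogonal to $\mathcal I_k$ has a $\subseteq$-cofinal subfamily of size at most $\omega_2$. Then $\mathcal I$ satisfies one of the alternatives of* PID.

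*Proof.* We use a small version of Todorcevic's side-condition poset (see [16]). Assume $X\subseteq\omega_2$. Call a subset of $X$ *small* if it is a countable union of sets orthogonal to $\mathcal I$. Assume $X$ is not small.

Fix a large regular $\chi$. Take $\mathcal M\prec H(\chi)$ of size $\omega_2$, closed under countable sequences, with $\omega_2\cup\{\mathcal I\}\subseteq\mathcal M$. By hypothesis and elementarity:
$$\text{every set orthogonal to }\mathcal I_k\text{ has a superset in }\mathcal M\text{ orthogonal to }\mathcal I_k.\tag{3}$$

A *triple* is a tuple $(M,x,a)$ such that:

- $M\prec\mathcal M$ is countable and $\mathcal I\in M$;
- the *point* $x\in X$ lies in no small set belonging to $M$, so in particular $x\notin M$;
- $a\in\mathcal I$ almost contains every member of $\mathcal I\cap M$.

Every $M$ as in the first item occurs in a triple, because $X$ is not small and $\mathcal I$ is a P-ideal.

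A condition of $\mathbb S$ is a finite set of triples that can be listed so that each belongs to the model of the next. Put $q\le p$ if $q\supseteq p$ and, whenever $(M,x,a)\in p$ and a triple of $q\setminus p$ has its point in $M$, that point lies in $a$. Since $\mathbb S\subseteq\mathcal M$, we have $|\mathbb S|\le\omega_2$.

**Properness.** Let $M^*$ be a countable elementary submodel of a much larger $H(\chi')$, with $\mathcal M,\mathcal I,\mathbb S\in M^*$. Let $p\in\mathbb S\cap M^*$. Add to $p$ a triple $(M_1,x_1,a_1)$ with $M_1=M^*\cap\mathcal M$, obtaining $q\le p$. We show that $q$ is $(M^*,\mathbb S)$-generic.

Let $D\in M^*$ be dense and open, and let $r\le q$ lie in $D$. Write $r$ as $r_0=r\cap M_1$ followed by $(M_1,x_1,a_1),\dots,(M_k,x_k,a_k)$. Let $F$ be the set of $(y_1,\dots,y_k)\in X^k$ such that some member of $D$ consists of $r_0$ followed by $k$ triples with these points. Then $F\in M^*$ and $(x_1,\dots,x_k)\in F$.

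*Claim. $F$ is not orthogonal to $\mathcal I_k$.*

Otherwise, (3) and elementarity give $F_k\in M_1$ with $F\subseteq F_k\perp\mathcal I_k$. For $i=k,\dots,1$, put
$$F_{i-1}=\{\vec y\in X^{i-1}:\{y:\vec y^{\,\frown}y\in F_i\}\text{ is not small}\}.$$
All these sets belong to $M_1$. If $(x_1,\dots,x_i)\in F_i$, then the section of $F_i$ above $(x_1,\dots,x_{i-1})$ belongs to $M_i$ and contains $x_i$, so it is not small. By downward induction, the empty sequence belongs to $F_0$.

Let $u\subseteq X$ be finite. We recursively choose $y_i\in(M_1\cap a_1)\setminus u$ with $(y_1,\dots,y_i)\in F_i$. At stage $i$, the relevant section belongs to $M_1$ and is not small. So it includes an infinite member of $\mathcal I\cap M_1$. That member is a subset of $M_1$ and is almost contained in $a_1$, so we can choose $y_i$ in it.

Since $u$ was arbitrary, $F_k\cap(a_1)^k$ contains infinitely many tuples with pairwise disjoint ranges. They form an infinite member of $\mathcal I_k$, contradicting $F_k\perp\mathcal I_k$. This proves the claim.

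By elementarity, there is an infinite $b\subseteq F$ in $\mathcal I_k\cap M^*$. Its projections belong to $\mathcal I\cap M_1$, so they are almost contained in $a_1\cap\dots\cap a_k$. The projection maps are finite-to-one on $b$. Hence some $\vec y\in b$ has all its entries in $a_1\cap\dots\cap a_k$.

We have $\vec y\in M^*$, so we may choose $r'\in D\cap M^*$ witnessing $\vec y\in F$. All triples of $r'$ belong to $M_1$, so $r'\cup r$ is a condition. It extends $r'$, because no $x_j$ belongs to $M_1$. It extends $r$, because each $y_i$ lies in every $a_j$ and in no model of $r_0$. This proves properness.

**The uncountable set.** Fix one such pair $M^*,q$. Then $q$ forces that every countable ordinal belongs to a model occurring in the generic filter $\dot G$. Indeed, a least counterexample would lie in $M^*[\dot G]\cap\omega_1=M_1\cap\omega_1$, and $M_1$ occurs in $q$.

By $\mathsf{PFA}(\mathfrak c)$ below $q$, there is a filter $J\subseteq\mathbb S$ whose models cover $\omega_1$. Distinct triples occurring in $J$ have distinct points. So the set $A$ of these points is uncountable.

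Let $A_0\subseteq A$ be countable. Choose $\gamma<\omega_1$ outside the models of the corresponding triples. Take $p\in J$ and $(M,x,a)\in p$ with $\gamma\in M$. This triple comes after all those triples, so $A_0\subseteq M$. By the definition of the order, each member of $A_0$ either is a point of $p$ or lies in $a$. Hence $A_0\in\mathcal I$. ∎

## 6. Proof of the Main Theorem

Assume $\mathsf T_1$, and let $N$ be a minimal Nairian model of height $\xi$. Take $G$ and $G'$ as in Fact 2.3, and $\mathbb Q$ as in Fact 2.4. Let $H\subseteq\mathbb Q$ be generic over $V[G][G']$, and put $W=N[G][H]$. Then $W\models\mathsf{ZFC}$. The generic $G*H$ can be chosen to contain any given condition, so any sentence we verify in $W$ is forced over $N$.

Fix a cardinal $\lambda\ge\omega_2$ of $W$. Choose $\alpha<\xi$ with $V_{\lambda+\omega}^W\in N[G][H_\alpha]$. Put
$$\mathbb P=\mathbb P_{\max}*\dot{\mathbb Q}_\alpha\in N,\qquad g=G*H_\alpha,\qquad U=V[G][G'][H_\alpha].$$
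Then $N[g]\subseteq V[g]\subseteq U$, and $N[g]$ and $W$ have the same sets of rank below $\lambda+\omega$.

**Lemma 6.1.**

1. *Every set in $N[g]$ has size at most $\omega_2$ in $U$.*
2. *$\mathbb P$ is σ-closed in $V$.*
3. *If $X\in N[g]$, then every function $\omega_1\to X$ in $U$ belongs to $N[g]$.*
4. *Every subset of $\lambda$ in $U$ belongs to $V[g]$.*
5. *$U\models\mathsf{ZFC}+\mathfrak c=\omega_2+\mathsf{PFA}(\mathfrak c)$.*

*Proof.* By Lemma 4.1, each nonempty set in $N$ is a surjective image of $\mathbb R$ in $V$. So each set in $N[G]$ has size at most $\omega_2$ in $V[G]$, and (1) follows in the same way.

Since $G'$ adds no subsets of $\omega_2$, Fact 2.4(1) remains true with $V[G][G']$ in place of $V[G]$. Hence $\mathbb Q_\alpha$ is ${<}\omega_2$-directed closed in both $V[G]$ and $V[G][G']$.

For (2), take a decreasing sequence in $\mathbb P$ and a lower bound for its first coordinates. This bound forces that the second coordinates have a lower bound. Extend it to a condition forcing a particular name to be one.

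For (3), choose in $U$ a $\mathbb Q_\alpha$-name for each value of the function, from a fixed set of names in $N[G]$. By closure of $\mathbb Q_\alpha$, the sequence of names lies in $V[G][G']$. It therefore lies in $N[G]$.

For (4), a subset of $\lambda$ in $U$ has a name coded by a subset of $\lambda\times\mathbb Q_\alpha$. The generic $G'$ adds no such subsets.

For (5), only $\mathsf{PFA}(\mathfrak c)$ needs comment, and the argument is standard (compare [9]). Work in $V[G][G']$. Suppose $q$ forces that $\dot{\mathbb S}$ is a proper poset on a subset of $\omega_2$, with dense subsets $\dot D_i$ for $i<\omega_1$. The pairs $(q',\check\beta)$ with $q'\le q$ and $q'\Vdash\beta\in\dot{\mathbb S}$ form a proper poset of size at most $\omega_2$. By $\mathsf{PFA}(\mathfrak c)$, it has a directed subset of size at most $\omega_1$ meeting each set $\{(q',\check\beta):q'\Vdash\beta\in\dot D_i\}$. A lower bound for the first coordinates forces that the second coordinates generate the required filter. ∎

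By (3), $W$ and $U$ have the same $\omega_1$, $\omega_2$ and $P_{\omega_2}(\lambda)$. For the same reason, clubs in $P_{\omega_2}(\lambda)$, thin lists on $\lambda$, and P-ideals on $\lambda$ from $W$ remain such in $U$.

**ITP(ω₂) holds in $W$.** Let $\langle d_c\rangle\in W$ be a thin list on $\lambda$. For countable $a\subseteq\lambda$, put
$$B(a)=\bigcap_{a\subseteq c\in P_{\omega_2}(\lambda)}\{y\cap a:y\in L_c\}.$$
Then $B\in N[g]$. Thinness gives $|B(a)|\le\omega_1$, so $\mathbb R$ does not inject into $B(a)$, even in $U$.

Let $Y\in U$ be a cofinal branch. Then $Y\in V[g]$, and $Y\cap a\in B(a)$ for all $a$. By Theorem 4.2(a), $Y\in N[g]$. Thus all cofinal branches in $U$ belong to $P(\lambda)^{N[g]}$, which has size at most $\omega_2$ in $U$.

Proposition 5.1 now gives an ineffable branch $Y$ in $U$. It is cofinal, so it belongs to $W$. The set $\{c:d_c=Y\cap c\}$ meets every club of $U$, and hence every club of $W$. So $Y$ is an ineffable branch in $W$.

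**PID holds in $W$.** Let $\mathcal I\in W$ be a P-ideal on a set $X\subseteq\lambda$. Each $\mathcal I_k$ is computed in the same way in $W$, $N[g]$, $V[g]$ and $U$, and is a P-ideal in each. We may assume $X$ is infinite. Use a bijection in $N[g]$ to identify $X^k$ with an ordinal at most $\lambda$.

By Lemma 6.1(4) and Theorem 4.2(b), every set in $U$ orthogonal to $\mathcal I_k$ has an orthogonal superset in $N[g]$. These supersets form a family of size at most $\omega_2$ in $U$. So Proposition 5.2 applies in $U$, and there are two cases.

- There is $A\subseteq X$ of size $\omega_1$ with $[A]^\omega\subseteq\mathcal I$. Then $A\in W$ by Lemma 6.1(3), and $A$ has the same property there.
- We have $X=\bigcup_nY_n$ with each $Y_n\perp\mathcal I$. Since $\mathcal I_1=\mathcal I$, we can choose in $U$ sets $C_n\in N[g]$ with $Y_n\subseteq C_n\subseteq X$ and $C_n\perp\mathcal I$. By Lemma 6.1(3), the sequence $\langle C_n:n<\omega\rangle$ belongs to $W$.

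So $\mathcal I$ satisfies the dichotomy in $W$. Since $\lambda$ was arbitrary and $W$ satisfies Choice, the Main Theorem follows. ∎

**Proof of the Corollary.** The model $W$ is a set in a forcing extension of $V$, and consistency statements are arithmetic. Hence
$$\mathsf T_1\vdash\mathrm{Con}\big(\mathsf{ZFC}+\mathrm{ITP}(\omega_2)+\mathrm{PID}\big).$$
Relative consistency follows from Fact 2.4.

Suppose this consistency statement provably implied the consistency of a Woodin limit of Woodin cardinals. By Fact 2.4, $\mathsf T_1$ would then prove its own consistency. By Gödel's second incompleteness theorem, $\mathsf T_1$ would be inconsistent, and so would the existence of a Woodin limit of Woodin cardinals. ∎

**Scope.** Thinness is essential to the use of Theorem 4.2(a). The argument does not determine the strength of Weiß's stronger principle ISP(ω₂), or of PFA. It is also compatible with the theorems of Viale and Weiß [17], which concern particular kinds of extensions of ZFC models, since the ground model here does not satisfy Choice.
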